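\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\eQ}{\mathsf Q}
\newcommand{\eT}{\mathsf T}
\newcommand{\eB}{\mathsf B}
\newcommand{\eS}{\mathsf S}

\title{Random planar maps of large central charge\\ need not be branched polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random planar map is coupled to matter of central charge $\cc$ by weighting its law by the power $-\cc/2$ of its Laplacian determinant. For $\cc\le1$ the scaling limit should be Liouville quantum gravity. For $\cc>1$, and especially for large $\cc$, it has long been expected to be a branched polymer, that is, the continuum random tree. We prove that this expectation fails for quadrangulations when $\cc\ge10$, for loopless triangulations and bipolar-oriented triangulations when $\cc\ge24$, and for simple quadrangulations when $\cc$ is large. These maps crumple: two vertices have degree proportional to the volume, typical distances stay bounded, and the diameter is logarithmic. We also find the asymptotics of the partition function, which give string susceptibility exponent $2-\cc/2$ in place of the predicted $1/2$. In contrast, we show that general planar maps with the same weight do converge to the continuum random tree when $\cc\ge60$. Thus, for large $\cc$, the central charge does not determine the universality class.
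\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A planar map is a connected graph drawn on the sphere without crossings, considered up to orientation-preserving homeomorphisms. Much of the theory of random planar maps is guided by one principle. If a map is sampled together with a critical statistical mechanics model, then its large-scale geometry should depend only on the \emph{central charge} $\cc$ of that model. It should not depend on local rules, such as the degrees of the faces.

For $\cc\le1$ the predicted limit is $\gamma$-Liouville quantum gravity (LQG), where $\cc=25-6(2/\gamma+\gamma/2)^2$, and there is strong rigorous support for the principle. Bipolar orientations, which have $\cc=-7$, are a good example. Kenyon, Miller, Sheffield, and Wilson~\cite{kmsw} obtained the same peanosphere limit for a large class of face degree distributions. Gwynne, Holden, and Sun~\cite{ghs} showed that a bipolar-oriented triangulation and its dual converge jointly, in this sense, to one $\sqrt{4/3}$-LQG surface. For spanning trees, which have $\cc=-2$, convergence under conformal embeddings was recently proved in~\cite{holden,hy}.

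The standard way to realize an arbitrary central charge is to sample a map $M$ of a given size with probability proportional to
\begin{equation}\label{eq:weight}
\tau(M)^{-\cc/2},
\end{equation}
where $\tau(M)$ is the number of spanning trees of $M$, equivalently the determinant of its reduced Laplacian. When $\cc$ is a positive integer, \eqref{eq:weight} is, up to a factor depending only on the number of vertices, the partition function of $\cc$ independent discrete Gaussian free fields. One then has the discretization of Polyakov's random surface in $\R^\cc$ introduced in~\cite{adf,david85,kkm}.

For $\cc>1$ the parameter $\gamma$ is not real. The prevailing picture, based on heuristics and simulations~\cite{cates,adjt,david97}, is that the map then degenerates into a \emph{branched polymer}. In probabilistic terms, a map of size $n$ with distances divided by $n^{1/2}$ should converge to Aldous's continuum random tree (CRT), and its partition function should have polynomial correction $n^{-3/2}$. The picture is usually regarded as safest when $\cc$ is large; see the account in~\cite{ghpr}. Convergence to the CRT has been proved for several related models: Fortuin--Kasteleyn maps with $q>4$~\cite{feng}, block-weighted maps~\cite{stufler,fs}, and maps built from supercritical LQG and conditioned to be finite~\cite{bgs}. To our knowledge, the behavior of~\eqref{eq:weight} itself had not been determined rigorously for any $\cc>1$.

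In this paper we determine it for large $\cc$ in five ensembles of maps. In four of them, including quadrangulations and bipolar-oriented triangulations, the branched polymer picture is false. The map consists of two vertices joined in parallel by a linear number of small, asymptotically independent pieces. In the fifth ensemble, that of all planar maps, the picture is correct.

The mechanism is simple. Joining $j$ pieces in parallel multiplies their weights and then costs a further factor of order $j^{-\cc/2}$, which comes from their total conductance. This cost is only polynomial. When $\cc$ is large, it is cheaper to put a positive fraction of the volume into one parallel family than to spread the volume over a tree of small families. The main work is to show that no other structure can compete. For this we need lower bounds on $\tau$ which are sharp for the optimal configuration and gain exponentially away from it.

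The possibility of a crumpled phase is not a new idea. Phases dominated by vertices of large degree appear in the early non-rigorous studies~\cite{adfo,bkkm}, where the weight is also allowed to depend on the vertex degrees. The phenomenon we find is a relative of condensation in simply generated trees~\cite{js,janson}. Those results do not apply directly, since the weight of a piece depends on the conductances of all the pieces nested inside it. Our basic bound on $\tau$ (Lemma~\ref{lem:entropy}) is a weighted form of a known entropy inequality; see~\cite{aov}.

\subsection{Basic notation}

\begin{notation}
Throughout, $\beta:=\cc/2$. We write $a_n\sim b_n$ if $a_n/b_n\to1$. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$. Constants may depend on $\cc$ and on the ensemble unless they are called universal.
\end{notation}

\begin{notation}
For a graph $G$ with conductances $C=(C_e)$, we set $\tau(G;C):=\sum_T\prod_{e\in T}C_e$, where the sum is over spanning trees. By the matrix-tree theorem this is the determinant of the weighted Laplacian with one row and the corresponding column removed.
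\end{notation}

\subsection{Background}

\subsubsection{The ensembles}\label{sec:ens}

Maps are rooted at an oriented edge. We consider the following ensembles, each with a weight $w$.
\begin{itemize}
\item[$\eQ$:] Quadrangulations, with multiple edges allowed; $w=1$.
\item[$\eT$:] Triangulations without loops, with multiple edges allowed; $w=1$.
\item[$\eB$:] The same maps as in $\eT$, where $w(M)$ is the number of bipolar orientations of $M$. These are the acyclic orientations whose only source is the tail of the root edge and whose only sink is its head.
\item[$\eS$:] Simple quadrangulations; $w=1$.
\end{itemize}
The \emph{size} $|M|$ is the number of vertices minus $2$. Let $d=2$ for $\eQ,\eS$ and $d=3$ for $\eT,\eB$, so that a map of size $n$ has $dn$ edges. Define
\[
Z_n:=\sum_{|M|=n}w(M)\tau(M)^{-\beta},\qquad \PP_n[M]:=Z_n^{-1}w(M)\tau(M)^{-\beta}.
\]
Thus $\eB$ is the bipolar-oriented triangulation coupled to further matter of central charge $\cc$.

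A \emph{link} is an edge in the ensembles $\eQ,\eT,\eB$, and a diagonal of a face in the ensemble $\eS$. A map of size $n\geq2$ has $dn$ links. In $\eS$ we identify the root edge with the oriented diagonal which starts at its tail and lies in the face on its left. For size one we keep only the path with two edges, rooted at the diagonal joining its ends. So in all cases a map is rooted at an oriented link, whose endpoints $a,b$ we call the \emph{poles}. The \emph{multiplicity} of a link is the number of links with the same endpoints.

The number of bipolar orientations does not depend on the choice of the root edge~\cite{gz}. Hence in all four ensembles $\PP_n$ is invariant under moving the root to a uniformly chosen oriented link.

\subsubsection{Two-terminal graphs}

For a connected graph $H$ with two poles, let $f(H)$ be the number of spanning trees of the graph obtained by identifying the poles. Then $C(H):=\tau(H)/f(H)$ is the effective conductance between the poles. We use two standard facts.
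\begin{itemize}
\item Under parallel composition, $f$ is multiplicative and $C$ is additive.
\item Suppose an edge $e$ of a graph $G$ is replaced by $H$. The number of spanning trees of the new graph is $f(H)$ times the value of $\tau(G;C)$ with $C_e=C(H)$.
\end{itemize}

\subsection{Statement of main results}

\begin{theorem}\label{thm:main}
There is a universal constant $\cc_0$ such that the following holds in each of the cases
\begin{equation}\label{eq:cases}
\eQ\text{ with }\cc\ge10,\qquad \eT\text{ or }\eB\text{ with }\cc\ge24,\qquad \eS\text{ with }\cc\ge\cc_0 .
\end{equation}
Let $M_n$ have law $\PP_n$. There are positive constants $A,z_c,\kappa,k_1,k_2$ with the following properties.
\begin{enumerate}[(i)]
\item $Z_n\sim A\,z_c^{-n}\,n^{-\cc/2}$.
\item The two largest vertex degrees of $M_n$, divided by $n$, both converge in probability to $\kappa$. The third largest, divided by $n$, converges in probability to $0$.
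\item The graph distance between two independent uniform vertices of $M_n$ is tight.
\item With high probability, $M_n$ has diameter at most $k_2\log n$ and contains $\sqrt n$ vertices at mutual distances at least $k_1\log n$.
\end{enumerate}
\end{theorem}

By (iv), no deterministic rescaling of the distances in $M_n$ has a compact Gromov--Hausdorff limit other than a point, even along a subsequence. In particular the CRT is not a limit. With the convention that the polynomial correction to $Z_n$ is $n^{\gamma_{\rm str}-2}$, assertion (i) says that $\gamma_{\rm str}=2-\cc/2$. The branched polymer value is $1/2$.

Suppose $\cc$ is an integer. Given $M_n$, let $X$ be the random map from its vertices to $\R^\cc$ which vanishes at the tail of the root and has density proportional to $\exp(-\frac12\sum_{uv}|X_u-X_v|^2)$, the sum being over edges. A branched polymer embedded in this way has extent $n^{1/4}$.

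\begin{cor}\label{cor:gauss}
In the cases~\eqref{eq:cases}, $|X_u-X_v|$ is tight for independent uniform vertices $u,v$. Moreover, for a constant $k_3$, the image of $X$ has diameter at most $k_3\log n$ with high probability.
\end{cor}

Our second theorem shows that the outcome depends on the ensemble.

\begin{theorem}\label{thm:crt}
Let $\cc\ge60$. Sample a rooted planar map with $n$ edges, with loops and multiple edges allowed, with probability proportional to~\eqref{eq:weight}. With distances divided by $n^{1/2}$, it converges in law in the Gromov--Hausdorff topology to a constant multiple of the CRT. Its partition function is asymptotic to $A'z_0^{-n}n^{-3/2}$ for some $A',z_0>0$.
\end{theorem}

\begin{remark}
Our results say nothing about $1<\cc<10$, where a branched polymer phase may well exist in all of these ensembles. If it exists for quadrangulations, Theorem~\ref{thm:main} shows that it ends in a second phase transition. The case $\eS$ shows that crumpling is not an artifact of multiple edges. We do not treat simple triangulations, for which we lack a sharp lower bound on $\tau$. We have not optimized the thresholds.
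\end{remark}

\subsection{Outline}

In Section~\ref{sec:decomp} we decompose a map into primitive pieces joined in parallel, and we bound the weight of a piece in terms of the pieces nested inside it. In Section~\ref{sec:piece} we show that the weights of pieces can be normalized to a probability measure with finite mean size, and we prove tail estimates for this measure. In Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main} from the renewal theorem and re-rooting invariance. Theorem~\ref{thm:crt} is proved in Section~\ref{sec:crt}.

\section{Decomposition into primitive pieces}\label{sec:decomp}

\subsection{Parallel decomposition}

Call a map \emph{primitive} if its root link has multiplicity one. For a primitive map $F$ and $z>0$, set
\[
\mu_z(F):=w(F)f(F)^{-\beta}z^{|F|}.
\]
Let $\rho(F)$, the \emph{depth} of $F$, be the largest distance from a vertex of $F$ to the set of poles.

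\begin{lem}\label{lem:parallel}
In each ensemble, maps $M$ whose root link has multiplicity $j$ are in bijection with sequences $(F_1,\dots,F_j)$ of primitive maps. As a graph, $M$ is the parallel composition of the $F_i$. We have $|M|=\sum_i|F_i|$ and
\begin{equation}\label{eq:parallel}
z^{|M|}w(M)\tau(M)^{-\beta}=\Big(\sum_{i=1}^jC(F_i)\Big)^{-\beta}\prod_{i=1}^j\mu_z(F_i).
\end{equation}
Furthermore $\frac12\le C(F)\le d|F|$ for every primitive $F$, and $C(F)\ge1$ in $\eQ,\eT,\eB$.
\end{lem}

\begin{proof}
The $j$ links joining the poles cut the sphere into $j$ regions, which are ordered starting from the root. Gluing together the two sides of a region gives a primitive map. This operation is reversible.

The weight $w$ is multiplicative. Indeed, in a bipolar orientation the two edges of a $2$-cycle point the same way, and the part of the map which they separate from the root is bipolar-oriented between their endpoints. Conversely, any such orientation of that part can be used. Now~\eqref{eq:parallel} follows from $\tau(M)=\prod_if(F_i)\sum_iC(F_i)$.

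Finally, the poles of $F$ are joined by an edge, or by a path of length two in $\eS$, and $C(F)$ is at most the number of edges of $F$.
\end{proof}

The rest of this section is devoted to the following proposition. It contains everything we need to know about the individual ensembles.

\begin{prop}\label{prop:core}
In each of the cases~\eqref{eq:cases} there are numbers $z_*>0$, $a_m\ge0$, $\alpha_m\ge\alpha>2$ for $m\ge1$, and an injective encoding of primitive maps of the following form. A primitive map $F$ is encoded by a \emph{core} $K$, which has a size $m\ge1$ and $dm-1$ \emph{slots}, together with a sequence of $j_e-1\ge0$ primitive maps in each slot $e$. The maps in the slots are called the \emph{children} of $F$. Moreover:
\begin{enumerate}[(a)]
\item $|F|$ is $m$ plus the total size of the children, and $\rho(F)$ is at most $m$ plus the largest depth of a child. A slot with $j_e\ge2$ gives two vertices joined by at least $j_e$ links, in every map in which $F$ occurs as a piece or as a descendant of a piece.
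\item There are numbers $A(K)\geq0$, whose sum over cores of size $m$ is at most $a_m$, such that for $z\le z_*$,
\begin{equation}\label{eq:dom}
\mu_z(F)\le A(K)\prod_{e}j_e^{-\alpha_m}\prod_{\text{children }F'}\mu_z(F').
\end{equation}
\item $\sum_{|F|=1}\mu_{z_*}(F)=1$.
\item Put $\zeta_m:=\sum_{j\ge1}j^{-\alpha_m}$ and $\theta_m:=(dm-1)\,a_m\,\zeta_m^{dm-2}\sum_{j\ge1}(j-1)j^{-\alpha_m}$. Then $a_m\zeta_m^{dm}$ decays geometrically in $m$, and $\theta:=\sum_m\theta_m<1$.
\end{enumerate}
\end{prop}

\subsection{An entropy inequality}

\begin{lem}\label{lem:entropy}
Let $T$ be a random spanning tree of a graph $G$, with any law, and suppose $x_e:=\PP[e\in T]>0$ for every edge $e$. Then for all positive conductances,
\[
\tau(G;C)\ge\prod_e(C_e/x_e)^{x_e}.
\]
\end{lem}

\begin{proof}
The reduced Laplacian is linear in $C$ and $\log\det$ is concave, so $\log\tau(G;\cdot)$ is concave. The random conductances $Y_e:=\mathbf 1_{e\in T}C_e/x_e$ have mean $C_e$, and $\tau(G;Y)=\prod_{e\in T}C_e/x_e$. Apply Jensen's inequality.
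\end{proof}

By Edmonds's theorem~\cite{edmonds}, a non-negative vector $x$ is the vector of marginals of a random spanning tree if and only if the following holds. Its total mass is the number of vertices minus one, and the edges inside any set of $k+1$ vertices have mass at most $k$.

\subsection{Quadrangulations and triangulations}

\begin{proof}[Proof of Proposition~\ref{prop:core} for $\eQ,\eT,\eB$]
Let $F$ be primitive. Define the interior of a $2$-cycle to be the side which does not contain the root. Two $2$-cycles on different pairs of vertices cannot cross, so the maximal interiors are disjoint. Collapsing each of them to a single edge gives a simple map $K$ in the same ensemble. This is the core, and its size is $m$.

The slots are the $dm-1$ non-root edges of $K$. We recover $F$ by gluing $j_e-1$ primitive maps in parallel to each such edge $e$. Assertion (a) is clear.

Let $H$ be $K$ with the root edge contracted. Give the edge $e$ the conductance $C_e:=1+\sum C(F')\ge j_e$, where the sum is over the children in that slot. Then
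\begin{equation}\label{eq:subst}
f(F)=\tau(H;C)\prod_{F'}f(F'),\qquad w(F)=w(K)\prod_{F'}w(F').
\end{equation}

The graph $H$ has $m+1$ vertices and $dm-1$ edges. A simple planar graph on $v\ge3$ vertices has at most $3v-6$ edges, and at most $2v-4$ if it is bipartite. It follows that any $k+1$ vertices of $H$, with $1\le k\le m$, span at most $dk-1$ edges, whether or not the merged poles are among them. Since $m(dk-1)/(dm-1)\le k$, the constant vector $x_e=m/(dm-1)$ satisfies Edmonds's conditions. Lemma~\ref{lem:entropy} gives
\[
\tau(H;C)\ge\Big(d-\frac1m\Big)^m\prod_ej_e^{\,m/(dm-1)}.
\]
So~\eqref{eq:dom} holds with
\[
\alpha_m:=\frac{\beta m}{dm-1}\geq\frac\beta d,\qquad A(K):=w(K)z_*^m\Big(d-\frac1m\Big)^{-\beta m}.
\]
Bernoulli's inequality gives $(d-1/m)^m\ge(d-1)d^{m-1}$. It remains to choose $z_*$ and check (c) and (d).

\emph{The case $\eQ$, with $\beta\ge5$.} There are two primitive maps of size one, both with $f=1$. So (c) holds with $z_*=1/2$. The number of rooted simple quadrangulations of size $m$ equals the number of rooted non-separable maps with $m$ edges, which is $2(3m-3)!/(m!\,(2m-1)!)$~\cite{tutte63}. This is $2$ for $m=1$ and $1$ for $m=2$, and successive ratios are at most $27/4$. Thus we can take
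\[
a_1=1,\qquad a_m=\frac1{128}\Big(\frac{27}{256}\Big)^{m-2}\quad(m\ge2).
\]
We have $\alpha_1\ge5$ and $\alpha_m\ge5/2$. In terms of the Riemann zeta function, $\zeta(4)-\zeta(5)<0.046$, $\zeta(5/2)<1.35$, and $\zeta(3/2)-\zeta(5/2)<1.28$. Hence $a_m\zeta_m^{2m}=O(0.2^m)$ and
\[
\theta\le0.046+1.28\sum_{m\ge2}(2m-1)\,a_m\,1.35^{2m-2}<0.13.
\]

\emph{The cases $\eT$ and $\eB$, with $\beta\ge12$.} The only primitive map of size one is the triangle, for which $f=2$ and $w=1$. So (c) holds with $z_*=2^\beta$. Every loopless triangulation has at least one bipolar orientation. The total number of bipolar-oriented triangulations of size $m$ is $2(3m)!/(m!\,(m+1)!\,(m+2)!)\le27^{m-1}$~\cite{tutte73}. Since $27(2/3)^{12}<0.21$, we can take $a_m=0.21^{m-1}$.

Here $\alpha_m\ge4$, $\zeta(4)<1.083$, and $\zeta(3)-\zeta(4)<0.12$. Hence $a_m\zeta_m^{3m}=O(0.27^m)$ and
\[
\theta\le0.12\sum_{m\ge1}(3m-1)\,0.21^{m-1}\,1.083^{3m-2}<0.6.\qedhere
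\]
\end{proof}

\subsection{Simple quadrangulations}

In $\eS$, the primitive map of size one is the path $a,v,b$, which has $f=2$. Lemma~\ref{lem:entropy} gives only $f(F)\ge2^{|F|}$, and we must show that larger cores do exponentially worse. We first describe the cores.

Let $F$ be primitive with $|F|\ge2$, and draw the edge $ab$ in its root face. Apply Tutte's decomposition of a $2$-connected graph into bonds, cycles, and $3$-connected components~\cite{tutte66}. Let $K$ be the component containing $ab$. It is not a bond, because $F\setminus\{a,b\}$ is connected. It is not a cycle, because $F$ has no cut vertex. So $K$ is simple and $3$-connected. The map $F$ is obtained from $K$ by deleting $ab$ and replacing certain edges, called \emph{virtual}, by larger two-terminal graphs. The remaining edges are called \emph{real}.

Let $xy$ be virtual. Each of the two faces bordering the graph inserted at $xy$ has degree at most four and uses at least two edges outside that graph. Suppose $x$ and $y$ had different colors in the bipartition of $F$. Then the inserted graph would be bounded on each side by an edge $xy$, which is impossible since $F$ is simple. So $x$ and $y$ have the same color.

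It follows that the two faces of $K$ at $xy$ are triangles whose other edges are real. It also follows that the inserted graph is a simple quadrangulation rooted at the diagonal $xy$. By Lemma~\ref{lem:parallel}, this graph is a parallel composition of $j_{xy}-1\ge1$ primitive maps, and its conductance satisfies
\[
C_{xy}\ge(j_{xy}-1)/2\ge j_{xy}/4.
\]

The real edges form a simple quadrangulation $K_0$ of some size $m\ge2$. It has $2m$ edges, and there are at most $m$ virtual edges. Let $H$ be $K$ with $ab$ contracted, with conductance $1$ on real edges and $C_{xy}$ on virtual ones. Then~\eqref{eq:subst} holds.

\begin{lem}\label{lem:gap}
There is a universal $\delta_0>0$ such that $\tau(H;C)\ge2^me^{\delta_0m}\prod_{e\text{ virtual}}j_e^{\delta_0}$.
\end{lem}

\begin{proof}
Call the vertices other than $a,b$ \emph{inner}. Any $k+1$ vertices of $H$ span at most $2k$ real edges. By Nash-Williams's theorem~\cite{nw}, the $2m$ real edges split into two spanning trees of $H$. Let $L_1,L_2$ be the Laplacians of these trees, and let $L_3$ be the weighted Laplacian of the virtual edges, all restricted to the inner vertices. Then $\det L_1=\det L_2=1$ and $\tau(H;C)=\det(L_1+L_2+L_3)$.

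For a set $U$ of inner vertices, let $L_i^U$ be the principal submatrix indexed by $U$. We claim that
\begin{equation}\label{eq:schur}
2^{-m}\tau(H;C)\ge\frac{\det(L_1^U+L_2^U+L_3^U)}{\sqrt{\det(2L_1^U)\det(2L_2^U)}}.
\end{equation}
To see this, write each determinant as the determinant of its $U$-block times the determinant of the Schur complement of that block. The Schur complement is monotone and superadditive on positive definite matrices. Also $\det(S_1+S_2)\ge\sqrt{\det(2S_1)\det(2S_2)}$ for positive definite $S_1,S_2$, by concavity of $\log\det$. Together these give~\eqref{eq:schur}.

Let $N$ be the number of inner vertices of degree at most $3$ in $K_0$. All degrees in $K_0$ are at least $2$, and they sum to $4m$. Hence
\[
\deg a+\deg b+\sum_{v\text{ inner},\ \deg v\ge5}(\deg v-4)\le2N.
\]
So at most $13N$ real edges have an endpoint which is not an inner vertex of degree $4$. We distinguish two cases.

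\emph{Case 1: $N\ge m/13$.} Since $K$ is planar, we can choose a set $U$ of at least $N/6$ of these $N$ vertices, no two of them adjacent in $K$. The matrices $L_i^U$ are diagonal. A vertex of real degree $3$ contributes a factor at least $3/(2\sqrt2)>1$ to~\eqref{eq:schur}. A vertex of real degree $2$ meets a virtual edge, since $K$ is $3$-connected, and so contributes at least $5/4$.

\emph{Case 2: $N<m/13$.} At least $m$ real edges join two inner vertices of degree $4$. Among these we can greedily choose at least $m/25$ which form an induced matching of $K_0$. Let $U$ be the set of their endpoints, and discard $L_3^U$ in~\eqref{eq:schur}. Then $L_1^U$ and $L_2^U$ are block diagonal with $2\times2$ blocks. Corresponding blocks are distinct, since the matching edge lies in exactly one of the two trees. They also belong to a fixed finite set of positive definite matrices. By strict concavity of $\log\det$, each block contributes a factor bounded below by a universal constant larger than $1$.

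In both cases we get $\tau(H;C)\ge2^me^{\delta_1m}$ for a universal $\delta_1>0$.

Next, the virtual edges split into three forests of the simple planar graph $K$, and hence into six forests of $H$. Each of these extends to a spanning tree of $H$ by adding real edges. Taking the geometric mean of the weights of the six trees gives
\[
\tau(H;C)\ge4^{-m}\prod_{e\text{ virtual}}j_e^{1/6}.
\]
Raise the first bound to the power $1-t$ and this one to the power $t$, for a small universal $t>0$, and multiply.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core} for $\eS$]
Take $z_*=2^\beta$, so that (c) holds. For $|F|\ge2$, the core is $K$ with its virtual edges marked, and the slots are the virtual edges. The map of size one is its own core. In both cases we add slots which are always empty, to bring their number up to $2m-1$.

Assertion (a) holds because $K_0$ is connected, and because $j_e-1$ children in a slot $xy$ are bordered by $j_e$ faces with diagonal $xy$. There are at most $C_0^m$ cores of size $m$, for a universal $C_0$. By~\eqref{eq:subst} and Lemma~\ref{lem:gap}, assertion (b) holds with
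\[
\alpha_m=\delta_0\beta,\qquad a_1=1,\qquad a_m=(C_0e^{-\delta_0\beta})^m\quad(m\ge2).
\]
As $\beta\to\infty$ we have $\zeta_m\to1$ uniformly in $m$, and $\theta\to0$. So (d) holds for large $\beta$.
\end{proof}

\section{The law of a primitive piece}\label{sec:piece}

From now until the end of Section~\ref{sec:proof} we work in one of the cases~\eqref{eq:cases}. Define
\[
\Lambda:=\frac1{1-\theta}\sum_{m\ge1}m\,a_m\zeta_m^{dm-1}<\infty.
\]

\begin{lem}\label{lem:zc}
There is $z_c\in(0,z_*]$ such that $\mu:=\mu_{z_c}$ is a probability measure on primitive maps. Its mean size $\bar m$ is at most $\Lambda$.
\end{lem}

\begin{proof}
For $h\ge1$ consider the polynomials
\[
D_h(z):=\sum_{|F|\le h}\mu_z(F),\qquad E_h(z):=zD_h'(z)=\sum_{|F|\le h}|F|\mu_z(F).
\]
Suppose $z\le z_*$ and $D_h(z)\le1$. Multiply~\eqref{eq:dom} by $|F|=m+\sum|F'|$ and sum. The children of a map of size at most $h$ also have size at most $h$, so
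\[
E_h(z)\le\sum_mm\,a_m\zeta_m^{dm-1}+\theta E_h(z).
\]
That is, $E_h(z)\le\Lambda$.

Let $z_h$ be the positive solution of $D_h(z_h)=1$. By Proposition~\ref{prop:core}(c), $z_*=z_1\ge z_2\ge\cdots$. The limit $z_c$ is positive, because $f\ge1$ and the total $w$-weight of maps of size $n$ grows at most exponentially. Integrating the bound $E_h\le\Lambda$ over $[z_c,z_h]$ gives
\[
1-\Lambda\log(z_h/z_c)\le D_h(z_c)\le1.
\]
Let $h\to\infty$.
\end{proof}

Since $\mu$ has total mass one, we can now sum~\eqref{eq:dom} with the children treated as independent samples from $\mu$.

\begin{lem}\label{lem:depth}
There are constants $c,C>0$ such that $e^{-Cr}\le\mu[\rho\geq r]\le Ce^{-cr}$ for all integers $r\geq1$.
\end{lem}

\begin{proof}
Let $q(r):=\mu[\rho>r]$. If $\rho(F)>r$, then either $m>r$ or some child has depth larger than $r-m$. By~\eqref{eq:dom} and a union bound over the children,
\[
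q(r)\le\sum_{m>r}a_m\zeta_m^{dm-1}+\sum_{m\le r}\theta_m\,q(r-m).
\]
By Proposition~\ref{prop:core}(d) we can choose $v>1$ such that $\sum_m\theta_mv^m<1$ and $\sum_ma_m\zeta_m^{dm-1}v^m<\infty$. Induction on $r$ gives $q(r)\le Cv^{-r}$.

For the lower bound, take $r+1$ concentric $3$-cycles or $4$-cycles, join consecutive cycles to form a simple map in the ensemble, and place the poles on the outermost cycle. This gives a primitive map $F$ of size $O(r)$ and depth at least $r$. Since $f(F)\le2^{d|F|}$, its $\mu$-mass is at least $e^{-Cr}$.
\end{proof}

Let $J(F)$ be the largest value of $j_e$ over all slots of $F$ and of its descendants. The next lemma shows that a piece can be large only by containing a large parallel family.

\begin{lem}\label{lem:trunc}
There is $\eta>0$ such that for all large real $L$, with $s:=\eta(\log L)/L$,
\[
\sum_{F:\,J(F)\le L}\mu(F)\big(e^{s|F|}-1\big)\le(\Lambda+1)s.
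\]
\end{lem}

\begin{proof}
Put $\Lambda':=\Lambda+1$ and choose $\eta$ with $\Lambda'\eta<\alpha-2$. Let $g_h$ be the above sum restricted to $|F|\le h$, so $g_0=0$. Define
\[
\Phi_L(u,v):=\sum_ma_mv^m\Big(\sum_{1\le j\le L}j^{-\alpha_m}u^{j-1}\Big)^{dm-1}.
\]
Let $W(F'):=e^{s|F'|}$ if $|F'|\le h-1$ and $J(F')\le L$, and let $W(F'):=1$ otherwise. Then $W\ge1$, and $W$ has $\mu$-mean $1+g_{h-1}$. If $F$ contributes to $g_h$, then $e^{s|F|}-1=e^{sm}\prod_{F'}W(F')-1$. The right side is non-negative for every choice of core and children. So summing~\eqref{eq:dom} gives
\[
g_h\le\Phi_L(1+g_{h-1},e^s)-\Phi_L(1,1).
\]

By induction on $h$, it suffices to show that $\Phi_L(1+\Lambda's,e^s)-\Phi_L(1,1)\le\Lambda's$ for large $L$. The series $\Phi_L$ has non-negative coefficients, so this difference is at most
\begin{equation}\label{eq:mvt}
s\,\big(\Lambda'\partial_u\Phi_L+e^s\partial_v\Phi_L\big)(1+\Lambda's,e^s).
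\end{equation}
The function $x\mapsto(\log x)/x$ is decreasing for $x\ge3$. Hence
\[
(1+\Lambda's)^j\le\max(j,3)^{\Lambda'\eta}\qquad\text{for }j\le L.
\]
By our choice of $\eta$ and dominated convergence, the inner sums in $\Phi_L$ and their $u$-derivatives, evaluated at $u=1+\Lambda's$, converge as $L\to\infty$ to $\zeta_m$ and $\sum_j(j-1)j^{-\alpha_m}$. The convergence is uniform in $m$.

The geometric decay in Proposition~\ref{prop:core}(d) lets us pass to the limit in the sum over $m$. Thus the coefficient of $s$ in~\eqref{eq:mvt} tends to
\[
\Lambda'\theta+\Lambda(1-\theta)=\Lambda'-(1-\theta)<\Lambda'.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix $\delta\in(0,1/\bar m)$ so small that $\eta(1/\delta-\Lambda-1)>\beta+1$. Call a link of a map of size $n$ \emph{heavy} if its multiplicity is at least $\delta n$. We first analyze maps whose root is heavy. We then show that almost all of the weight is carried by maps having some heavy link, and conclude by re-rooting.

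\subsection{Maps with a heavy root}

Let $F_1,F_2,\dots$ be independent with law $\mu$. Let $\nu$ be the first $j$ with $|F_1|+\dots+|F_j|\ge n$, and let $R_n$ be the event that this sum equals $n$. On $R_n$, let $M$ be the map with pieces $F_1,\dots,F_\nu$. By~\eqref{eq:parallel}, for every set $\mathcal E$ of maps,
\begin{equation}\label{eq:renewal}
z_c^nZ_n\,\PP_n[\mathcal E]=\E\Big[\mathbf 1_{R_n}\mathbf 1_{M\in\mathcal E}\Big(\sum_{i\le\nu}C(F_i)\Big)^{-\beta}\Big].
\end{equation}

Let $\bar C:=\E[C(F_1)]$, which is finite since $C(F)\le d|F|$. Let $\kappa$ be $1/\bar m$ times the mean degree of a pole of $F_1$. This is the same for the two poles, since reversing the root preserves $\mu$.

For $0<\eps<\delta$, let $\mathcal G_\eps$ be the set of maps of size $n$ having two vertices $a',b'$ with the following properties.
\begin{itemize}
\item The number of links joining $a'$ and $b'$ is positive and within $\eps n$ of $n/\bar m$.
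\item The degrees of $a'$ and $b'$ are within $\eps n$ of $\kappa n$. All other degrees are at most $\eps n$.
\item At most $\eps n$ vertices are at distance more than $r(\eps)$ from $\{a',b'\}$.
\item The two properties in Theorem~\ref{thm:main}(iv) hold.
\end{itemize}
The constants $r(\eps),k_1,k_2$ are chosen in the next proof. Note that $\mathcal G_\eps$ does not depend on the root.

\begin{lem}\label{lem:heavyroot}
We have
\begin{equation}\label{eq:heavyroot}
z_c^nZ_n\,\PP_n[\text{root is heavy}]\sim\frac1{\bar m}\Big(\frac{\bar Cn}{\bar m}\Big)^{-\beta}.
\end{equation}
Moreover, $\PP_n[\text{root is heavy},\ \mathcal G_\eps^c]\to0$ for each $\eps$.
\end{lem}

\begin{proof}
The size of $F_1$ has finite mean and equals $1$ with positive probability. So the renewal theorem gives $\PP[R_n]\to1/\bar m$. By the law of large numbers, $\nu/n\to1/\bar m>\delta$ and $n^{-1}\sum_{i\le\nu}C(F_i)\to\bar C/\bar m$. When $\nu\ge\delta n$, the weight in~\eqref{eq:renewal} is at most $(\delta n/2)^{-\beta}$. Bounded convergence gives~\eqref{eq:heavyroot}.

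The same bound on the weight, together with the lower bound on $Z_n$ contained in~\eqref{eq:heavyroot}, shows that
\[
\PP_n[\text{root is heavy},\ \mathcal G_\eps^c]\le C\,\PP[R_n,\ M\notin\mathcal G_\eps].
\]
We check that the right side tends to $0$, taking $a',b'$ to be the poles.

The number of links joining the poles, and their degrees, are controlled by the law of large numbers. Any other vertex has degree at most $d\max_{i\le n}|F_i|$, which is $o(n)$ since $\bar m<\infty$.

The distance from a vertex to the poles can be computed inside its own piece. So the third property follows from the law of large numbers, once $r(\eps)$ is so large that $\E[|F_1|;\rho(F_1)>r(\eps)]<\eps\bar m/2$.

Finally, by Lemma~\ref{lem:depth} we can choose $k_1,k_2$ so that the following holds with high probability. All of $F_1,\dots,F_n$ have depth at most $\frac13k_2\log n$, and at least $\sqrt n$ of the first $\lfloor\delta n\rfloor$ have depth at least $k_1\log n$. The poles are at distance at most $2$, and every path between different pieces passes through a pole. This gives the last property.
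\end{proof}

\subsection{Existence of a heavy link}

\begin{lem}\label{lem:exists}
With high probability, $M_n$ has a heavy link.
\end{lem}

\begin{proof}
Let $L=\delta n$ and $s=\eta(\log L)/L$. A map with no heavy link has $j\le L$ pieces. By Proposition~\ref{prop:core}(a), each of them has $J\le L$. Using~\eqref{eq:parallel}, the bound $C(F)\ge1/2$, and Lemma~\ref{lem:trunc}, we get
\begin{align*}
z_c^nZ_n\,\PP_n[\text{no heavy link}]
&\le2^\beta\sum_{j\le L}e^{-sn}\Big(\sum_{J(F)\le L}\mu(F)e^{s|F|}\Big)^j\\
&\le2^\beta L\,e^{-sn+(\Lambda+1)sL}
=2^\beta L^{1-\eta(1/\delta-\Lambda-1)}.
\end{align*}
By our choice of $\delta$ this is $o(n^{-\beta})$. On the other hand, $z_c^nZ_n\ge cn^{-\beta}$ by~\eqref{eq:heavyroot}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y$ be the number of heavy links of $M_n$. By re-rooting invariance, for every event $\mathcal E$ which does not depend on the root,
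\begin{equation}\label{eq:reroot}
\PP_n[\text{root is heavy},\ \mathcal E]=\E_n\Big[\frac Y{dn};\ \mathcal E\Big].
\end{equation}
If $Y>0$, then $Y\ge\delta n$. So Lemmas~\ref{lem:heavyroot} and~\ref{lem:exists} give
\[
\PP_n[\mathcal G_\eps^c]\le\PP_n[Y=0]+\frac d\delta\,\PP_n[\text{root is heavy},\ \mathcal G_\eps^c]\to0.
\]
Since $\eps$ is arbitrary, and $a',b'$ are at distance at most $2$, this proves (ii), (iii), and (iv).

The multiplicity of a link is at most the degree of either endpoint. So on $\mathcal G_\eps$, only links joining $a'$ and $b'$ can be heavy. Hence $Y/n\to1/\bar m$ in probability, and~\eqref{eq:reroot} shows that $\PP_n[\text{root is heavy}]\to1/(d\bar m)$. Substituting into~\eqref{eq:heavyroot} gives
\[
Z_n\sim d\,(\bar m/\bar C)^{\beta}\,z_c^{-n}\,n^{-\beta},
\]
which is (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
Given $M_n$, each coordinate of $X_u-X_v$ is a centered Gaussian. Its variance is the effective resistance between $u$ and $v$, which is at most their graph distance. The first assertion now follows from (iii). The second follows from (iv), the Gaussian tail bound, and a union bound over pairs of vertices.
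\end{proof}

\section{General planar maps}\label{sec:crt}

In this section we prove Theorem~\ref{thm:crt}, so $\beta\ge30$. The number of spanning trees is multiplicative over the blocks of a map, that is, over its maximal non-separable submaps. Let $b_n$ be the sum of $\tau^{-\beta}$ over rooted non-separable maps with $n$ edges, and let $B(y):=1+\sum_{n\geq1}b_ny^n$. The loop and the single edge give $b_1=2$. By Tutte's decomposition~\cite{tutte63}, the generating function $G$ of all weighted maps satisfies $G(z)=B(zG(z)^2)$.

We use the following known criterion. Suppose that
\begin{equation}\label{eq:subcrit}
2yB'(y)=B(y)\quad\text{for some positive $y$ smaller than the radius of convergence of $B$.}
\end{equation}
Then the block-weighted map with $n$ edges, with distances divided by $n^{1/2}$, converges in law in the Gromov--Hausdorff topology to a multiple of the CRT~\cite{stufler}. Moreover, the coefficients of $G$ are asymptotic to $A'z_0^{-n}n^{-3/2}$, as for any simply generated family of trees whose critical point lies inside the disk of convergence; see~\cite{janson}. To verify~\eqref{eq:subcrit} we need one more lower bound on $\tau$.

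\begin{lem}\label{lem:deg3}
A non-separable map $M$ with $v\geq1$ vertices of degree at least $3$ satisfies $\log\tau(M)\ge v/6$.
\end{lem}

\begin{proof}
Suppressing a vertex of degree $2$ contracts an edge, so it does not increase $\tau$. We may therefore assume that $M$ is a loopless graph with $v$ vertices, all of degree at least $3$.

Let $R_e$ be the probability that $e$ lies in the uniform spanning tree, and let $s_u:=\sum_{e\ni u}R_e$. Then $\sum_us_u=2(v-1)$. Since $R_e$ is the effective resistance across $e$, we have $R_e\ge1/\deg u$ whenever $e\ni u$. Hence
\[
\sum_{e\ni u}R_e(1-R_e)\ge1-\frac{s_u}{\deg u}\ge1-\frac{s_u}3.
\]
Summing over $u$ gives $\sum_eR_e(1-R_e)\ge v/6$. By Lemma~\ref{lem:entropy},
\[
\log\tau(M)\ge\sum_eR_e\log(1/R_e)\ge\sum_eR_e(1-R_e).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crt}]
Cycles and their duals contribute to $B$ a series with radius of convergence $1$. Let $M$ be any other non-separable map with at least two edges.

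No edge of $M$ is incident both to a vertex of degree $2$ and to a face of degree $2$. So the edges split into maximal \emph{runs}. A run is a single edge, a path whose internal vertices have degree $2$, or a family of parallel edges separated by faces of degree $2$. Replacing each run by one edge gives a non-separable map with, say, $m$ edges. Its vertices and faces correspond to those of $M$ having degree at least $3$.

By Euler's formula, $M$ has at least $m/2$ such vertices or at least $m/2$ such faces. Since $\tau$ is invariant under duality, Lemma~\ref{lem:deg3} gives $\tau(M)\ge e^{m/12}$.

There are at most $(27/4)^m$ rooted non-separable maps with $m$ edges. The generating function of a run is $h(y)=y+2y^2/(1-y)$. The position of the root within its run changes the coefficients by at most a linear factor. Therefore the radius of convergence of $B$ is at least $y$ whenever $y<1$ and
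\[
\tfrac{27}4\,h(y)\,e^{-\beta/12}<1.
\]
This holds for $y=0.51$, since $\frac{27}4h(0.51)<10.7<e^{5/2}$.

Finally, the equation in~\eqref{eq:subcrit} reads $\sum_{n\ge1}(2n-1)b_ny^n=1$. Its left side vanishes at $y=0$, and it is at least $1$ at $y=1/2$ because $b_1=2$. So there is a solution in $(0,1/2]$, and~\eqref{eq:subcrit} holds.
\end{proof}

\end{document}
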